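\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cn}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\allowdisplaybreaks

\title{Existence of self-similar surfaces for the surface diffusion flow\\ with large conical data and arbitrary contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Mullins' model of thermal grooving for surfaces in $\R^3$, that is, the surface diffusion flow with a prescribed contact angle and zero flux along a planar wall. For every contact angle and every conical Lipschitz graph, we construct a forward self-similar solution which starts from this cone. No smallness, symmetry or compatibility is assumed, and the same result holds in the whole space. The profile is a real analytic conformal immersion, possibly with isolated branch points. For smooth cones in the whole space it is proper, and outside a compact set it is a graph asymptotic to the cone. The proof combines a non-variational Plateau problem with a monotonicity formula along the level curves of $|X|^2+4H^2$.
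\end{abstract}

%===============
\section{Introduction}
%===============
The subject of this paper is the Mullins problem for surfaces in $\R^3$, and our aim is to find its self-similar solutions far from equilibrium. Let $\{\Gamma(t)\}_{t>0}$ be a family of oriented surfaces whose boundaries lie on the wall $\Pi:=\{X\in\R^3\mid X_1=0\}$, and which move according to
\begin{equation}\label{geometric}
\left\{\begin{array}{ll}
V=-\Delta_\Gamma H&\text{on }\Gamma(t),\\
N\cdot e_1=-\sin\beta&\text{on }\partial\Gamma(t),\\
\partial_\nu H=0&\text{on }\partial\Gamma(t).
\end{array}\right.
\end{equation}
In this system $N$ is the unit normal, $V$ is the normal velocity, $H=-\dv_\Gamma N$ is the mean curvature, $\nu$ is the conormal, and $\beta\in(-\pi/2,\pi/2)$. The second line fixes the contact angle, and the third line says that no mass flows through the wall.

Mullins~\cite{Mu} introduced this model to describe the groove which forms where a grain boundary reaches the surface of a heated crystal. He solved its small slope approximation in self-similar form. For the nonlinear flow of curves, Asai--Giga~\cite{AG} constructed a self-similar solution for small $\beta$ with a linearized no-flux condition. Asai--Kohsaka~\cite{AK}, which is our starting point, treated the original no-flux condition, again for small $\beta$. Giga--Katayama~\cite{GK2} extended the theory to all dimensions. They allow any $\beta$, but the gradient of the initial graph has to be uniformly close to that of the plane $X_3=X_1\tan\beta$. In the whole space, Koch--Lamm~\cite{KL} obtained self-similar solutions from cones with a small Lipschitz constant, and Du--Yip~\cite{DY} proved their stability.

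All of these solutions are small perturbations of a stationary line or plane. For large conical data we are aware only of numerical and asymptotic studies, such as that of Lamstaes--Eggers~\cite{LE} on circular tips. By contrast, large self-similar solutions are known to exist for the mean curvature flow (Ilmanen~\cite{Il}) and for the Navier--Stokes equations (Jia--\v{S}ver\'ak~\cite{JS}, Korobkov--Tsai~\cite{KT}).

We treat two cases together. In the half space case (H) we set $\Omega:=\{(x,y)\in\R^2\mid x\ge0\}$. In the whole space case (W) we set $\Omega:=\R^2$ and drop the boundary conditions. The initial surface is the cone
\[
\Cn:=\{(p,a(p))\mid p\in\Omega\},
\]
where $a:\Omega\to\R$ is Lipschitz and positively homogeneous of degree one. Its upward unit normal is denoted by $N_\Cn$. The flow preserves neither graphs (Elliott--Maier-Paape~\cite{EM}) nor embeddedness (Giga--Ito~\cite{GI}), and its solitons may cross the wall (Kagaya--Kohsaka~\cite{KK}). We therefore work with parametrized surfaces.

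\begin{definition}\label{def:ss}
A \emph{profile} is a pair of real analytic maps $X:\Omega\to\R^3$ and $H:\Omega\to\R$ with the following properties. The map $X$ is conformal, i.e., $|X_x|=|X_y|$ and $X_x\cdot X_y=0$. The zeros of $\nabla X$, called branch points, are isolated. Away from them, $H$ is the mean curvature with respect to $N=X_x\times X_y/|X_x\times X_y|$, and the surfaces $\Gamma(t)$ parametrized by $t^{1/4}X$ satisfy \eqref{geometric} classically, with $X(\partial\Omega)\subset\Pi$.

The self-similar solution $t^{1/4}X$ \emph{starts from} $\Cn$ if there are bounded simply connected domains $D(t)$, open in $\Omega$, such that as $t\to0^+$:
\begin{itemize}
\item[(i)] $D(t)$ exhausts $\Omega$, and $t^{1/4}|X|\to\infty$ uniformly on the relative boundary of $D(t)$;
\item[(ii)] for every $\psi\in C_c(\R^3\times S^2)$,
\[
\int_{D(t)}\psi(t^{1/4}X,N)\,t^{1/2}|X_x\times X_y|\,dxdy\ \longrightarrow\ \int_\Cn\psi(X,N_\Cn)\,d\mathcal H^2 .
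\]
\end{itemize}
\end{definition}

Our main result, Theorem~\ref{thm:main}, is that \emph{for every $\beta$ and every $a$ there is a self-similar solution which starts from $\Cn$}. The cone may be arbitrarily steep, it may have edges, and it need not meet the wall at the prescribed angle. For smooth cones in case (W), Theorem~\ref{thm:smooth} shows that the profile is proper, has at most finitely many branch points, and near infinity is a graph whose height and slope approach those of $\Cn$.

The method differs from that of \cite{AG,AK,GK2,KL}. Following Giga--Miyakawa~\cite{GM}, those papers solve the evolution problem by a contraction argument and deduce self-similarity from uniqueness. This yields unique graphical solutions, but it requires smallness. We solve the profile equation $\frac14X\cdot N=-\Delta_\Gamma H$ on larger and larger pieces of the surface, in the spirit of \cite{KT}. We rely on the identity
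\begin{equation}\label{RW}
\Delta_\Gamma(|X|^2+4H^2)=4+8|\nabla_\Gamma H|^2,
\end{equation}
which was found by Rybka--Wheeler~\cite{RW} for curves and by Giga--Katayama~\cite{GK1} in general, and was used there to prove non-existence results. In conformal coordinates, \eqref{RW} says that $(X,2H)$ solves a semilinear system with a one-sided condition of the kind studied by Frehse~\cite{Fr} and Wiegner~\cite{Wi}.

Two difficulties remain. First, we have no variational principle for this system, so conformality cannot be obtained by minimization. We obtain it from an entropy-type penalization of the boundary parametrization. Second, the approximate solutions must stay close to the cone on all large scales. We measure this by a calibration excess, similar to the relative entropy of \cite{FHLS}, and prove that the normalized excess is almost monotone along suitable level curves of $|X|^2+4H^2$.

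The plan of the paper is the following. Section~\ref{sec:pre} contains the conformal formulation and the definition of the excess. The Plateau problem is solved in Section~\ref{sec:plateau}. Subsection~\ref{sub:slices} establishes the estimates on level curves, Subsection~\ref{sub:main} states and proves the main theorem, and Subsection~\ref{sub:smooth} deals with smooth cones. The local estimates up to the wall are proved in the appendix.

%===============
\section{Preliminaries}\label{sec:pre}
%===============
In case (H) we set $b:=-\sin\beta$, $I:=\partial\Omega$ and $\pi_*:=\pi$, and we extend $a$ evenly to $\R^2$. In case (W) we set $b:=0$, $I:=\emptyset$ and $\pi_*:=2\pi$, and all conditions on $I$ or $\Pi$ are void. Let $m$ be the Lipschitz constant of $a$, and put
\[
\kappa:=\min\Bigl\{\frac{1-|b|}2,\ \frac1{4\sqrt{1+m^2}}\Bigr\},\qquad L:=\frac{10}{\kappa^2}.
\]
Constants depend only on $b$ and $m$ unless we indicate otherwise. We write $z=x+iy=\rho e^{i\varphi}$ for points of $\Omega$. For $X\in\R^3$ we write $X^\flat:=(X_1,X_2)$, and $\vartheta$ is the polar angle of $X^\flat$.

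Let $\lambda\ge0$. A \emph{$\lambda$-solution} is a smooth map $Y=(X,h)$ from a relatively open subset of $\Omega$ to $\R^3\times\R$ such that, with $W:=X_x\times X_y$,
\begin{gather}
\Delta X=\lambda hW,\qquad \Delta h=-\lambda X\cdot W,\label{sys}\\
X_1=0,\quad \partial_xX_2=b\,\partial_yX_3,\quad \partial_xX_3=-b\,\partial_yX_2,\quad \partial_xh=0\qquad\text{on }I.\label{bc}
\end{gather}
This problem is invariant under holomorphic changes of the variable $z$ which preserve $I$. If $Y$ is a $\lambda$-solution, then $Y/r$ is an $r^2\lambda$-solution. We call $Y$ conformal if $X$ is conformal.

A conformal $\frac12$-solution on $\Omega$ with non-constant $X$ gives a profile, with $H=h/2$. Indeed, \eqref{sys} is then the profile equation, and \eqref{bc} gives $W_1=b|X_y|^2$, that is, $N\cdot e_1=b$. Since $|b|<1$, \eqref{bc} satisfies the complementing condition, so $Y$ is analytic up to $I$ (see \cite[Section 6.7]{Mo}). Since $|\partial_{\bar z}X_z|\le C|X_z|$ locally, the lowest order Taylor term of $X_z$ at any point is holomorphic. Hence the zeros of $X_z$ are isolated.

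In case (H) we extend $Y$ by the reflection $Y(-x,y)=(-X_1,X_2,X_3,h)(x,y)$. Then \eqref{sys}--\eqref{bc} becomes
\[
\mathcal LY:=\Delta Y-\partial_x(\tilde b\,\mathsf AY_y)+\partial_y(\tilde b\,\mathsf AY_x)=\lambda(hW,-X\cdot W),
\]
where $\tilde b=b\operatorname{sgn}x$ and $\mathsf AY=(0,X_3,-X_2,0)$. As $|\tilde b|<1$, the perturbation argument of Meyers~\cite{Me} gives $p\in(2,4)$ such that $\mathcal L:W^{1,p}_0\to W^{-1,p}$ is an isomorphism on discs. Since $L^{2p/(2+p)}\subset W^{-1,p}$, a solution $Y\in W^{1,p}$ and a cut-off function $\zeta$ satisfy
\begin{equation}\label{meyers}
\|\nabla(\zeta Y)\|_{L^p}\le C\|\nabla Y\|_{L^2(\operatorname{supp}\zeta)}\|\nabla(\zeta Y)\|_{L^p}+C_\zeta .
\end{equation}
Here the constants depend on bounds for $\lambda$, $\sup|Y|$ and $\|\nabla Y\|_{L^2}$. The same holds near the boundary of a disc if the Dirichlet data are bounded in $C^1$.

The Hopf differential $\Phi:=X_z\cdot X_z$ is holomorphic because $\Delta X\cdot X_z=0$. It is real on $I$ by \eqref{bc}, so it stays holomorphic after the reflection. The map $X$ is conformal exactly when $\Phi=0$.

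We set
\[
u:=|Y|,\qquad E(D):=\int_D|\nabla Y|^2,\qquad J(D):=\int_D|\nabla h|^2 .
\]
By \eqref{sys} we have $Y\cdot\Delta Y=0$, so $\Delta u^2=2|\nabla Y|^2$, which is \eqref{RW}. For a vector field $\xi$ on $\R^3$ we define the $1$-forms
\[
\omega_\xi:=(\xi(X)\times X)\cdot dX,\qquad \eta_\xi:=\tfrac12*du^2-\omega_\xi,
\]
where $*dg=g_xdy-g_ydx$. Identifying $2$-forms with functions, we have
\begin{equation}\label{deta}
d\omega_\xi=\bigl(2\xi+(X\cdot\nabla)\xi-X\dv\xi\bigr)\cdot W,\qquad d\eta_\xi=|\nabla Y|^2-d\omega_\xi .
\end{equation}
If $\xi_1=b$ on $\Pi$, then $\eta_\xi$ vanishes along $I$ by \eqref{bc}. This applies to $\eta_*:=\eta_{be_1}$, which satisfies
\begin{equation}\label{etastar}
2\kappa|\nabla Y|^2\le d\eta_*\le2|\nabla Y|^2,\qquad |\eta_*|\le2u|\nabla Y| .
\end{equation}
The form $*dX_3+b\,dX_2$ also vanishes along $I$, and its differential is $\lambda hW_3$. Hence, for a Lipschitz function $g$ on $\R^4$,
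\begin{equation}\label{hW}
\lambda\Bigl|\int_Dg(Y)hW_3\Bigr|\le2\int_{\partial D\setminus I}|g(Y)||\nabla X|+2\operatorname{Lip}(g)E(D).
\end{equation}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:local}
Let $z_0\in\Omega$ and $\lambda\le\Lambda$, and let $Y$ be a $\lambda$-solution in $B_1(z_0)\cap\Omega$ whose $H^1$ norm is at most $\Lambda$. Then $|\nabla^kY(z_0)|\le C(k,\Lambda,b)$ for all $k\ge0$.
\end{lemma}

We now define the excess. Let $\sigma:=\Cn\cap S^2$ be parametrized counterclockwise by arc length, so that $N_\Cn=\sigma\times\sigma'$. Since $N_\Cn\cdot e_3\ge4\kappa$, we have $|\sigma^\flat|\ge4\kappa$, and the length of $\sigma$ is at most $\pi/(2\kappa)$. Consider the convex set
\[
\mathcal K:=\{\xi\in\R^3\mid|\xi|\le1,\ |\xi-\kappa e_3|\le1-\kappa^2\}.
\]
It contains every $\xi$ with $|\xi|\le|b|$, and every $\xi$ with $|\xi|\le1$ and $\xi_3\ge2\kappa$. A smooth $0$-homogeneous field $\xi:\R^3\setminus\{0\}\to\mathcal K$ is called \emph{admissible} if $\xi\cdot X=0$ everywhere and $\xi_1=b$ on $\Pi$. Its \emph{defect} is
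\[
\df(\xi):=\int_\sigma(1-\xi\cdot N_\Cn).
\]
Let $a_j$ be obtained from $a$ by convolution in the angular variable with even mollifiers. Then $a_j$ is homogeneous, smooth away from the origin, and even in case (H). Moreover $|\nabla a_j|\le m$ and $\nabla a_j\to\nabla a$ a.e. Let $N_j(X)$ be the upward unit normal of the graph of $a_j$ above $X^\flat$.

\begin{lemma}\label{lem:fields}
There are admissible fields $\xi^j$ such that $\df(\xi^j)\to0$ and, for each $X\notin\Cn$, $|\xi^j(X)|\le|b|$ for all large $j$.
\end{lemma}

\begin{proof}
Let $\top$ denote the projection onto $X^\perp$. Take smooth $0$-homogeneous functions $0\le\chi_j\le1$ which vanish near $\Pi$, whose supports on $S^2$ shrink to $\sigma$, and which tend to $1$ a.e.\ on $\sigma$. On these supports $N_j\cdot X/|X|\to0$ uniformly, so $N_j^\top\in\mathcal K$ there for large $j$. The fields $\xi^j:=\chi_jN_j^\top+(1-\chi_j)be_1^\top$ have the required properties.
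\end{proof}

A \emph{truncation} of an admissible field $\xi$ is a field $\hat\xi=\chi\xi+(1-\chi)be_1$, where $\chi=\chi(|X|)\in[0,1]$ is smooth, vanishes near $0$ and equals $1$ for $|X|\ge1/8$. The associated excess density and excess are
\[
f:=|\nabla X|^2-2\hat\xi(X)\cdot W+\tfrac12|\nabla h|^2\ \ge\ \tfrac12|\nabla h|^2,\qquad F_{\hat\xi}(D):=\int_Df .
\]
Since $\hat\xi\in\mathcal K$ and $2|W|\le|\nabla X|^2$, we have
\begin{align}
\kappa^2|\nabla X|^2&\le f+2\kappa W_3&&\text{everywhere},\label{coer}\\
\kappa^2|\nabla X|^2&\le f&&\text{where }|X|\ge\tfrac18\text{ and }|X^\flat|\le\tfrac\kappa2|X_3|.\label{axis}
\end{align}
For \eqref{axis}, note that $\xi\cdot X=0$ gives $\xi_3\le\kappa/2$ there, and then $\xi\in\mathcal K$ gives $|\xi|\le1-\kappa^2$.

For $\lambda\ge8^4$ and $\alpha:=\lambda^{-1/4}$, we denote by $\xi^\lambda$ the truncation with $\chi=\chi_0(|X|/\alpha)$. Here $\chi_0$ is fixed, vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Put
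\[
\tilde\xi(X):=\int_0^12\theta\,\xi^\lambda(\theta X)\,d\theta,\qquad\phi:=\dv\tilde\xi .
\]
Then $2\tilde\xi+(X\cdot\nabla)\tilde\xi=2\xi^\lambda$, and $\tilde\xi_1=b$ on $\Pi$. With $f$ defined by $\xi^\lambda$, we obtain
\begin{equation}\label{tilde}
\begin{gathered}
d\eta_{\tilde\xi}=f+\tfrac12|\nabla h|^2+\phi\,X\cdot W,\\
|\tilde\xi-\xi|\le2\alpha^2|X|^{-2},\qquad|\nabla^k\phi|\le C_\xi(\alpha+|X|)^{-k-1}\quad(k=0,1,2).
\end{gathered}
\end{equation}

Finally, fix a smooth non-decreasing function $\psi_0$ which vanishes near $0$ and equals $1$ on $[\kappa/100,\infty)$. Set
\[
\Theta:=\psi_0(|X^\flat|)\,d\vartheta,\qquad K(D):=\int_Dd\Theta .
\]
The form $\Theta$ vanishes along $I$, and $d\Theta=\psi_0'(|X^\flat|)|X^\flat|^{-1}W_3$. Thus \eqref{coer} gives
\begin{equation}\label{Kmono}
K(D)\ge-CF_{\hat\xi}(D)\qquad\text{for every measurable set }D .
\end{equation}

%===============
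\section{Plateau problem}\label{sec:plateau}
%===============
Let $B$ be the open unit disc, $B^+:=B\cap\Omega$ and $A:=\partial B\cap\Omega$. In case (H) we call $\pm i$ the corners.

\begin{proposition}\label{prop:plateau}
For each $\lambda\ge8^4$ there is a conformal $\lambda$-solution $Y$ in $B^+$, continuous up to $A$, such that $h=0$ on $A$ and $X|_A$ is a weakly monotone parametrization of $\sigma$. Moreover $E(B^+)\le L$, and every admissible field $\xi$ satisfies
\begin{equation}\label{top}
F_{\xi^\lambda}(B^+)\le\df(\xi)+C_\xi\lambda^{-1/4}.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1. A penalized problem.}
Fix $j$. Let $\sigma_j:\R/\ell\mathbb Z\to S^2$ be the counterclockwise arc-length parametrization of the intersection of $S^2$ with the graph of $a_j$ over $\R^2$, starting at $\vartheta=\pi/2$. Let $\mathcal Z$ be the space of pairs $(Y,q)\in W^{1,p}(B;\R^4)\times C(\partial B)$. In case (H) we require that $Y$ has the reflection symmetry and that $q(\pi-\varphi)=q(\varphi)$. For $(Y,q)\in\mathcal Z$ and $\theta\in[0,1]$, put
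\[
s(\varphi):=\ell\int_{\pi/2}^\varphi e^{\theta q}\Big/\int_0^{2\pi}e^{\theta q},
\]
and define $\mathcal T_\theta(Y,q)=(\widetilde Y,\tilde q)$ by
\begin{equation}\label{pen}
\left\{\begin{array}{l}
\mathcal L\widetilde Y=\theta\lambda(hW,-X\cdot W)\ \text{ in }B,\qquad\widetilde Y=(\sigma_j(s),0)\ \text{ on }\partial B,\\[2pt]
j^{-1}\tilde q\,'=\widetilde X_\rho\cdot\sigma_j'(s)-\mu\ \text{ on }\partial B,\qquad\int_{\partial B}\tilde q=0 .
\end{array}\right.
\end{equation}
The constant $\mu$ is the mean of $\widetilde X_\rho\cdot\sigma_j'(s)$. This product is understood as the conormal derivative $\widetilde Y_\rho-\tilde b\mathsf A\widetilde Y_\varphi\in W^{-1/p,p}(\partial B)$ multiplied by $(\sigma_j'(s),0)$, a vector which is orthogonal to $\mathsf A\widetilde Y_\varphi$. Thus $\tilde q\in W^{1-1/p,p}(\partial B)$.

The embeddings $L^{p/2}(B)\subset W^{-1,p}(B)$ and $C^1(\partial B)\subset W^{1-1/p,p}(\partial B)\subset C(\partial B)$ are compact. Hence $\mathcal T:\mathcal Z\times[0,1]\to\mathcal Z$ is continuous and compact, and $\mathcal T_0$ is constant. By the Leray--Schauder theorem \cite[Theorem 11.6]{GT}, $\mathcal T_1$ has a fixed point if the fixed points of all $\mathcal T_\theta$ form a bounded set.

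\textit{Step 2. The Hopf differential.}
Let $(Y,q)$ be a fixed point of $\mathcal T_\theta$ with $\theta>0$, and put $\varepsilon:=1/(j\theta)$. Since $p>2$, elliptic bootstrapping in \eqref{pen} shows that $Y$ and $q$ are smooth on $\overline{B^+}$ and $A$ away from the corners. The corners have zero capacity, so in integrations by parts they can be removed by logarithmic cut-off functions. The second line of \eqref{pen} gives
\[
X_\rho\cdot X_\varphi=\varepsilon s''+\mu s'\qquad\text{on }\partial B .
\]
On $\partial B$ we also have $4z^2\Phi=|X_\rho|^2-(s')^2-2iX_\rho\cdot X_\varphi$. In case (W) this function has mean zero, so $\mu=0$. In case (H), $\mu=0$ by parity.

Let $g$ be the harmonic extension of $s'$. It lies in $H^1(B)$ and is bounded between two positive constants. The holomorphic function $\Psi:=z^2\Phi-\varepsilon zg_z$ is integrable, and it is real on $\partial B$ away from the corners. By reflection it extends to the Riemann sphere with at most simple poles at the corners. In case (H) it is real on the imaginary axis as well. A function with a simple pole cannot be real on two orthogonal curves through the pole, so there are no poles. Therefore $\Psi\equiv\Psi(0)=0$. As $g$ is positive and has mean $\ell/2\pi$, we obtain
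\begin{equation}\label{hopf}
|\Phi(z)|\le\frac{C\varepsilon}{(1-|z|^2)^2}\quad\text{in }B,\qquad|X_\rho|^2-(s')^2=2\varepsilon g_\rho\quad\text{on }\partial B .
\end{equation}
We test the last equation with $1$ and with $1/g$, using Fatou's lemma at the corners. Since $\int_{\partial B}g_\rho=0$ and $\int_{\partial B}g_\rho/g=-\int_B|\nabla g|^2/g^2\le0$, we find
\begin{equation}\label{flux}
\int_{\partial B}|X_\rho|^2\le\int_{\partial B}(s')^2,\qquad\int_{\partial B}\frac{|X_\rho|^2}{s'}\le\ell,\qquad\text{and hence}\quad\int_{\partial B}|X_\rho|\le\ell .
\end{equation}

\textit{Step 3. A priori bounds.}
By \eqref{pen} and \eqref{flux}, $|q|\le j\ell$. Thus $s'$ is bounded in $L^\infty$ and $X_\rho$ is bounded in $L^2(\partial B)$, uniformly in $\theta$. Stokes' theorem for $\eta_*$ gives $2\kappa E(B^+)\le2\ell$, so $E(B^+)\le L$.

Since $u-1\in H_0^1(B)$, Hardy's inequality bounds the mean of $u^2$ over each disc $B_{1-|z|}(z)$. Lemma~\ref{lem:local} then yields
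\begin{equation}\label{int}
|\nabla^kY(z)|\le C(k,\lambda)(1-|z|)^{-k}\qquad(z\in B^+,\ k\ge0).
\end{equation}
Applying Stokes' theorem to $\zeta^2\eta_*$, we get
\[
\int_{B^+}\zeta^2|\nabla Y|^2\le C\int_{B^+}u^2|\nabla\zeta|^2+C\int_A\zeta^2(|X_\rho|+s').
\]
With a logarithmic cut-off function $\zeta$, this shows that the energy in small discs is small, uniformly in $\theta$ and in the center. Now \eqref{meyers} bounds $Y$ in $W^{1,p}(B)$. So $\mathcal T_1$ has a fixed point, whose first component we call $Y_j$.

\textit{Step 4. The excess.}
We claim that $Y_j$ satisfies
\begin{equation}\label{phiXW}
\Bigl|\int_{B^+}\phi\,X\cdot W\Bigr|\le C_\xi\alpha
\end{equation}
uniformly in $j$. Let $d:=X_3-a_j(X^\flat)$ and $\mathbf v:=\alpha^2\tanh(d/\alpha^2)\,\phi\,e_3$. As $d$ is homogeneous, \eqref{tilde} gives $|2\mathbf v+(X\cdot\nabla)\mathbf v|\le C_\xi\alpha$. The field $\mathbf v\times X$ is locally Lipschitz with continuous curl, so \eqref{deta} applies to it. Since $\omega_{\mathbf v}$ vanishes along $\partial B^+$, we obtain $|\int(\dv\mathbf v)X\cdot W|\le C_\xi\alpha$.

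The remainder
\[
\phi_1:=\phi-\dv\mathbf v=\phi\tanh^2(d/\alpha^2)-\alpha^2\tanh(d/\alpha^2)\,\partial_3\phi
\]
vanishes on $\sigma_j$, and its Lipschitz constant is at most $C_\xi\alpha^{-3}$. Testing the equation for $h$ with $\phi_1(X)$ gives $|\int\phi_1X\cdot W|\le C_\xi\lambda^{-1}\alpha^{-3}=C_\xi\alpha$. This proves \eqref{phiXW}. From \eqref{tilde} and \eqref{flux} we now get
\begin{equation}\label{topj}
F_{\xi^\lambda}(B^+)\le\int_A\eta_{\tilde\xi}+C_\xi\alpha\le\int_{X(A)}(1-\xi\cdot N_j)+C_\xi\alpha .
\end{equation}
The last integral tends to $\df(\xi)$ as $j\to\infty$.

\textit{Step 5. The limit.}
Compose $Y_j$ with an automorphism of $B$ so that $\vartheta(X_j(e^{i\varphi}))=\varphi$ for $\varphi=0,\pm\pi/2$. In case (H) this automorphism fixes the corners, and so it preserves $B^+$. The energy bound, \eqref{int}, \eqref{topj} and the estimate of $\Phi$ in \eqref{hopf} remain true, with $\varepsilon=1/j$.

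By the Courant--Lebesgue lemma the monotone boundary values are equicontinuous, as in the classical Plateau problem \cite{St}. Hence a subsequence converges uniformly on $\partial B$, weakly in $H^1$, and locally smoothly in $B^+$. The limit $Y$ is a conformal $\lambda$-solution with the stated trace, and \eqref{top} follows from Fatou's lemma.

Let $\varrho:=1-|z|\to0$. The energy of $Y$ in $B\cap B_{2\varrho}(z)$ tends to zero, so by \eqref{int} the oscillation of $Y$ on $B_{\varrho/2}(z)$ tends to zero. By the Poincar\'e and trace inequalities, so does the difference between the means of $Y$ over $B_{\varrho/2}(z)$ and over $\partial B\cap B_{2\varrho}(z)$. Thus $Y$ is continuous up to $A$.
\end{proof}

%===============
\section{Existence of a self-similar solution for large data}
%===============
\subsection{The estimates on level curves}\label{sub:slices}

In this subsection $Y$ is a conformal $\lambda$-solution in $B^+$ or in $\Omega$. A \emph{slice} at level $r>0$ is a compact connected component $c$ of $\{u=r\}$ on which $\nabla u\ne0$ and which meets $I$ transversally. It is a closed curve or an arc with both ends on $I$. We denote by $D(c)$ the bounded component of $\Omega\setminus c$, and by $\nu$ its outer normal. We orient $c$ as a part of $\partial D(c)$, so that $K(D(c))=\int_c\Theta$. We also put
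\[
F'_{\hat\xi}(c):=\int_c\frac f{|\nabla u|},\qquad J'(c):=\int_c\frac{|\nabla h|^2}{|\nabla u|}.
\]
A slice is called \emph{good} if
\begin{equation}\label{good}
u_\nu>0\ \text{ and }\ |X^\flat|\ge\frac{\kappa r}2\ \text{ on }c,\qquad\int_cd\vartheta=\pi_*,\qquad\int_c|\nabla Y|\le\frac{10r}\kappa .
\end{equation}
This notion is invariant under scaling of $Y$. By \eqref{etastar}, a good slice satisfies $E(D(c))\le Lr^2$.

The following lemma is the key estimate. The coefficient $r/2$ in \eqref{SV} is the one needed for the monotonicity of $r^{-2}F$.

\begin{lemma}\label{lem:slice}
For each $\varepsilon\in(0,1)$ there is $\delta>0$ with the following property. Let $\lambda\ge1/\delta$, let $\hat\xi$ be a truncation of an admissible field $\xi$, and let $c$ be a slice at level $r\in[\frac14,1]$ with $u_\nu>0$. Assume that $D:=D(c)$ satisfies
\[
E(D)\le1/\varepsilon,\qquad\varepsilon\le K(D)\le\pi_*+1,\qquad F_{\hat\xi}(D)+F'_{\hat\xi}(c)\le\delta .
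\]
Then $c$ is good, and with $D^*:=D\cap\{|X^\flat|>\kappa/16\}$ we have
\begin{align}
\max_ch^2&\le\varepsilon\bigl(J(D^*)+J'(c)\bigr)+\delta^{-1}\lambda^{-2},\label{poinc}\\
\Bigl|\int_c\eta_\xi\Bigr|&\le\frac r2F'_{\hat\xi}(c)+\varepsilon J(D^*)+\delta^{-1}\lambda^{-2}.\label{SV}
\end{align}
\end{lemma}

\begin{proof}
We prove the goodness and \eqref{poinc} by contradiction. Take a sequence of counterexamples with $\varepsilon$ fixed and $\delta\to0$. We omit its index and pass to subsequences freely.

\textit{Step 1. Convergence of $h$.}
Parametrize $c$ by $\mu\in[0,P]$, where $d\mu=u_\nu\,ds$, and denote $d/d\mu$ by a dot. By conformality there are an oriented orthonormal frame $(\mathbf n,\mathbf t,N)$ and $v\ge0$ such that $X_\nu/u_\nu=v\mathbf n$ and $\dot X=v\mathbf t$. Since
\[
f\ge|X_\nu|^2|N-\hat\xi|^2+\tfrac12|\nabla h|^2,
\]
both $v|N-\hat\xi|$ and $|\nabla h|/u_\nu$ tend to zero in $L^2(d\mu)$. Differentiating $u^2$ gives
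\[
vX\cdot\mathbf n=r-hh_\nu/u_\nu,\qquad vX\cdot\mathbf t=-h\dot h .
\]
We also have $|X\cdot N|\le C|N-\hat\xi|$, because $|X\cdot\hat\xi|\le1-\chi$ and $|N-\hat\xi|\ge(1-\chi)(1-|b|)$. Hence
\begin{equation}\label{vX}
\|vX-r\mathbf n\|_{L^2(d\mu)}\to0 .
\end{equation}
By \eqref{etastar} and \eqref{vX},
\[
rP=\int_c\eta_*+b\int_c\omega_{e_1}\le2/\varepsilon+|b|rP+o(1)P^{1/2}.
\]
So $P$ and $\int_c|X||\nabla X|$ are bounded, and $\osc_ch\to0$. By Stokes' theorem and \eqref{hW},
\[
\int_ch\Theta=\int_Ddh\wedge\Theta+\int_Dh\,d\Theta=O(\delta^{1/2}+\lambda^{-1}).
\]
As $\int_c\Theta\ge\varepsilon$ and $\int_c|\Theta|$ is bounded, we conclude that $\max_c|h|\to0$.

\textit{Step 2. The slice is good.}
Now $|X|-r\to0$ uniformly on $c$, so $\hat\xi=\xi$ on $c$. From \eqref{vX} and $\mathbf t=N\times\mathbf n$ we see that $v-1$, $|\xi|-1$ and $\dot X-\xi\times X/r$ tend to zero in $L^2(d\mu)$. Therefore $X_1\dot X_2-X_2\dot X_1-r\xi_3\to0$ in $L^2(d\mu)$. On the other hand, $\xi\in\mathcal K$ implies $2\kappa\xi_3\ge|\xi|^2-1+2\kappa^2$.

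Let $r\to r_\infty$ and $P\to P_\infty$. We have $P_\infty>0$, since $K(D)\ge\varepsilon$. The curves $X|_c$ converge uniformly, and weakly in $H^1$, to a curve $\gamma$ with
\[
|\gamma|=r_\infty,\qquad|\dot\gamma|\le1,\qquad\gamma_1\dot\gamma_2-\gamma_2\dot\gamma_1\ge\kappa r_\infty .
\]
Thus $|\gamma^\flat|\ge\kappa r_\infty$, and $\dot\vartheta\ge\kappa/r_\infty$ along $\gamma$. Eventually $|X^\flat|\ge\kappa r/2$ on $c$, and $K(D)=\int_cd\vartheta$ is an integer multiple of $\pi_*$. By assumption it equals $\pi_*$. It follows that $P_\infty\le2\pi r_\infty/\kappa$, and so $\int_c|\nabla Y|\to\sqrt2P_\infty<10r_\infty/\kappa$. Hence $c$ is eventually good.

\textit{Step 3. Proof of \eqref{poinc}.}
By Step 2, it must be \eqref{poinc} that fails along the sequence. Put $M:=\max_c|h|$ and $g:=h/M$. Then $\lambda M\to\infty$, and $\int_{D^*}|\nabla g|^2+\int_c\dot g^2d\mu\le1/\varepsilon$. So $g|_c$ converges uniformly to a function $g_\infty\not\equiv0$.

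Let $\psi\in C_c^\infty(\R^2\setminus\overline{B_{\kappa/16}})$ and $\Xi:=\psi(X^\flat)\,d\vartheta$. By \eqref{hW}, $\int_Dg\,d\Xi=O((\lambda M)^{-1})$. Stokes' theorem and \eqref{coer} then give
\[
\Bigl|\int_cg\,\Xi\Bigr|^2\le\frac C\varepsilon\int_D\psi(X^\flat)^2|\nabla X|^2+o(1)\le\frac C\varepsilon\int_D\psi(X^\flat)^2W_3+o(1).
\]
Writing $\psi$ in polar coordinates, the last integral equals $\int_c\bigl(\int_0^{|X^\flat|}\psi(\varrho,\vartheta)^2\varrho\,d\varrho\bigr)d\vartheta$. Along $\gamma$ the angle $\vartheta$ increases, by at most $2\pi$ in total. In the limit we therefore obtain
\[
\Bigl|\int_\gamma g_\infty\,\psi(\gamma^\flat)\,d\vartheta\Bigr|^2\le\frac C\varepsilon\|\psi\|_{L^2(\R^2)}^2 .
\]
So the image of the measure $g_\infty d\vartheta$ under $\gamma^\flat$ has an $L^2$ density. It is carried by a Lipschitz curve, so it vanishes. Since $\gamma^\flat$ is injective on $(0,P_\infty)$, we get $g_\infty\equiv0$, a contradiction.

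\textit{Step 4. Proof of \eqref{SV}.}
For small $\delta$, \eqref{poinc} gives $\hat\xi=\xi$ on $c$. Let $(p_1,p_2,p_3)$ and $(q_1,q_2,q_3)$ be the coordinates of $X$ and $\xi$ in the frame $(\mathbf n,\mathbf t,N)$. Along $c$ we have
\[
\eta_\xi=(|X_\nu|Q+hh_\nu)\,ds,\qquad Q:=p_1(1-q_3)+p_3q_1 .
\]
Since $q_1^2+q_2^2\le2(1-q_3)$, we have $Q^2\le2|X|^2(1-q_3)$. Using $\sum p_iq_i=0$, we find
\begin{align*}
p_1Q&=p_1^2(1-q_3)-p_3^2q_3-p_2p_3q_2\\
&\le(p_1^2+p_2^2)(1-q_3)+p_3^2(\tfrac12-q_3)\le|X|^2(1-q_3).
\end{align*}
The orthogonality also gives $p_3^2\le|X|^2(1-q_3^2)$, and hence
\[
p_1Q\ge(p_1^2-2|p_1||X|)(1-q_3)\ge-|X|^2(1-q_3).
\]
Put $f_0:=f-\frac12|\nabla h|^2=2|X_\nu|^2(1-q_3)$. Since $ru_\nu=|X_\nu|p_1+hh_\nu$ and $|X|\le r$, these bounds imply
\[
ru_\nu|X_\nu||Q|\le\tfrac12r^2f_0+r|hh_\nu|f_0^{1/2}.
\]
We divide by $ru_\nu$ and integrate. As $P\le10/\kappa$, we get
\[
\Bigl|\int_c\eta_\xi\Bigr|\le\frac r2\int_c\frac{f_0}{u_\nu}+CJ'(c)^{1/2}\max_c|h|\le\frac r2F'_{\hat\xi}(c)-\frac r8J'(c)+C\max_ch^2 .
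\]
Now \eqref{SV} follows from \eqref{poinc}, applied with a smaller $\varepsilon$, after decreasing $\delta$.
\end{proof}

A level set of $u$ may have many components. The next lemma selects a good one.

\begin{lemma}\label{lem:select}
There is $\delta_1\in(0,8^{-4})$ with the following property. Let $\lambda\ge1/\delta_1$. Let either $D=D(c)$ for a good slice $c$ at level $1$, or $D=B^+$ with $Y$ as in Proposition~\ref{prop:plateau}. If $F_{\xi^\lambda}(D)\le\delta_1$ for some admissible $\xi$, then $D$ contains a good slice at a level in $(\frac14,\frac12)$.
\end{lemma}

\begin{proof}
In both cases $E(D)\le L$, $K(D)=\pi_*$, and $D\cap\{u\le\frac12\}$ is compact. We apply \eqref{hW} with $g=h/(1+h^2)$. In the second case there is no boundary term, since $h=0$ on $A$. Together with \eqref{coer}, this gives
\[
\int_{D\cap\{|h|\ge1/8\}}|\nabla X|^2\le C\delta_1 .
\]
At a point where $u\ge\frac14$, $|h|<\frac18$ and $d\Theta\ne0$, we have $|X_3|\ge\frac18$, so \eqref{axis} applies. Therefore
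\[
K(D\cap\{u<r\})\ge\pi_*-C\delta_1\ge1\qquad\text{for all }r\in(\tfrac14,\tfrac12).
\]

By Sard's theorem and the coarea formula, we can choose such an $r$ for which $D\cap\{u=r\}$ consists of finitely many slices $c_i$ with
\[
\sum_i\int_{c_i}|\nabla X|\le10L,\qquad\sum_iF'_{\xi^\lambda}(c_i)\le10\delta_1 .
\]
Let $K_i:=\pm K(D(c_i))$, where the sign is that of $u_\nu$ on $c_i$. By Stokes' theorem, $\sum K_i\ge1$. If $c_i$ is an arc, we close $X(c_i)$ by a segment in $\Pi$, along which $\Theta$ vanishes. Since $\Theta$ has Lipschitz coefficients, $|K_i|\le C(\int_{c_i}|\nabla X|)^2$. Thus $\sum|K_i|^{1/2}\le C$, and it follows that $K_i\ge1/C$ for some $i$.

By \eqref{Kmono}, $-C\delta_1\le K(D(c_i))\le\pi_*+C\delta_1$. For small $\delta_1$ this forces $u_\nu>0$ on $c_i$, and Lemma~\ref{lem:slice} shows that $c_i$ is good.
\end{proof}

For a good slice $c$ at level $r$ and an admissible field $\xi$, we define the scale invariant quantity
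\[
\mathcal F_\xi(c):=r^{-2}\Bigl(\int_c\eta_\xi-\frac12J(D(c))\Bigr).
\]
Let $r\in[\frac14,1]$. We integrate \eqref{tilde} over $D(c)$, write $\phi X\cdot W=-\lambda^{-1}\phi\Delta h$, and integrate by parts. By \eqref{good}, this gives
\begin{equation}\label{compare}
\bigl|r^{-2}F_{\xi^\lambda}(D(c))-\mathcal F_\xi(c)\bigr|\le C_\xi(\alpha^2+\lambda^{-1}\alpha^{-2})\le C_\xi\lambda^{-1/2}.
\end{equation}

\begin{lemma}[Almost monotonicity]\label{lem:mono}
There is $\delta_2>0$, and for each admissible $\xi$ there are constants $r_\xi$ and $C_\xi$, with the following property. Let $c$ and $c'\subset D(c)$ be good slices of a conformal $\frac12$-solution, at levels $r\ge r_\xi$ and $r'\in(r/4,r/2)$. If $\mathcal F_\xi(c)\le\delta_2$, then
\[
\mathcal F_\xi(c')\le\mathcal F_\xi(c)+C_\xi/r .
\]
\end{lemma}

\begin{proof}
We replace $Y$ by $Y/r$. Then $\lambda=r^2/2$, and the two levels become $1$ and $\varrho_0:=r'/r$. Write $F=F_{\xi^\lambda}$. By \eqref{compare} we may assume that $F(D(c))\le2\delta_2$.

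The common regular values $\varrho\in(\varrho_0,1)$ of $u|_{D(c)}$ and $u|_{I\cap D(c)}$ form an open set of full measure. For such $\varrho$, let $c_\varrho$ be the outer boundary slice of the component of $\{u<\varrho\}$ which contains $c'$. Then $u_\nu>0$ on $c_\varrho$. The sets $D(c_\varrho)$ increase with $\varrho$ and lie between $D(c')$ and $D(c)$. So $G(\varrho):=F(D(c_\varrho))$ is non-decreasing, and $G'(\varrho)=F'(c_\varrho)$. By \eqref{Kmono}, $|K(D(c_\varrho))-\pi_*|\le C\delta_2\le1$.

Let $\delta$ be given by Lemma~\ref{lem:slice} for $\varepsilon=1/L$, and let $\delta_2\le\delta/32$. If $G'(\varrho)\ge\delta/2$, then $G(\varrho)\le\frac\varrho2G'(\varrho)$. Otherwise Lemma~\ref{lem:slice} applies to $c_\varrho$, and we combine \eqref{SV} with \eqref{compare}. The term $\varepsilon J(D^*)$ is absorbed by the term $-\frac12J$ in $\mathcal F_\xi$. In either case
\[
G(\varrho)\le\frac\varrho2G'(\varrho)+C_\xi\lambda^{-1/2}.
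\]
Thus $(\varrho^{-2}G)'\ge-C_\xi\lambda^{-1/2}$ a.e., and the singular part of this derivative is non-negative. We integrate over $(\varrho_0,1)$ and apply \eqref{compare} to $c$ and $c'$.
\end{proof}

\subsection{Existence of a self-similar solution}\label{sub:main}

\begin{theorem}\label{thm:main}
Let $a:\Omega\to\R$ be Lipschitz and positively homogeneous of degree one, and in case (H) let $\beta\in(-\pi/2,\pi/2)$. Then, in both cases (H) and (W), there is a self-similar solution of the surface diffusion flow which starts from the graph $\Cn$ of $a$ in the sense of Definition~\ref{def:ss}.
\end{theorem}

\begin{proof}
\textit{Step 1. A chain of good slices.}
Fix a small $\delta_3\le\frac12\min\{\delta_1,\delta_2\}$ and an admissible field $\xi^0$ with $32\df(\xi^0)\le\delta_3$. For large $R$, let $Y^R$ be $R$ times the solution of Proposition~\ref{prop:plateau} with $\lambda=R^2/2$. It is a conformal $\frac12$-solution. By Lemma~\ref{lem:select} it has a good slice at a level in $(R/4,R/2)$. By \eqref{top} and \eqref{compare}, this slice satisfies $\mathcal F_\xi\le16\df(\xi)+C_\xi R^{-1/2}$ for every admissible $\xi$.

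We now apply Lemmas~\ref{lem:select} and \ref{lem:mono} alternately, with $\xi=\xi^0$. The errors in Lemma~\ref{lem:mono} are dominated by a geometric series. So the process continues until the level drops below a large constant $r_*$ which does not depend on $R$. Numbering from the inside, we obtain good slices $c_0,\dots,c_n$ at levels $r_k$ such that, with $D_k:=D(c_k)$,
\[
c_k\subset D_{k+1},\qquad 2<r_{k+1}/r_k<4,\qquad r_*/4<r_0<r_* .
\]
Here $n\to\infty$ as $R\to\infty$.

Lemma~\ref{lem:mono} applies along the same chain to every admissible $\xi$ with $32\df(\xi)\le\delta_3$. Hence the map $Y^R/r_k$, for which $\lambda=r_k^2/2$, satisfies
\begin{equation}\label{chain}
F_{\xi^\lambda}(D_k)\le16\df(\xi)+C_\xi r_k^{-1/2}
\end{equation}
as soon as $r_k$ exceeds a constant depending on $\xi$. By the choice of $r_*$, for $\xi=\xi^0$ the left-hand side is at most $\delta_3$ for all $k$.

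\textit{Step 2. The limit $R\to\infty$.}
In case (H) good slices are arcs, and in this step we reflect them across $I$. So all $c_k$ are Jordan curves. Let $d_k$ be the diameter of $c_k$. After a translation, which is along $I$ in case (H), and a dilation of the variable $z$, we have $0\in D_0$ and $d_0=1$.

Let $z_k$ be a point of $c_k$ nearest to $c_{k+1}$. Every circle about $z_k$ with radius between $\dist(c_k,c_{k+1})$ and $d_k/2$ contains an arc in $\overline{D_{k+1}}$ which joins $c_k$ to $c_{k+1}$. Along this arc $u$ changes by at least $r_{k+1}/2$. The energy in $D_{k+1}$ is at most $2Lr_{k+1}^2$, so integration over the radii gives $\dist(c_k,c_{k+1})\ge d_k/C$. Consequently
\[
d_{k+1}\ge(1+1/C)d_k,\qquad B_{d_k/C}\subset D_{k+1}.
\]

Next let $d_k<\rho<\dist(0,c_{k+2})$, and consider the map $Y^R/r_{k+2}$. By \eqref{Kmono} and \eqref{chain},
\[
K(B_\rho\cap\Omega)\ge\pi_*-C\delta_3\ge1 .
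\]
So the image of $\partial B_\rho$ has length at least $1/C$. Integration over $\rho$ gives $\dist(0,c_{k+2})\le Cd_k$, and therefore $d_{k+1}\le Cd_k$.

Thus the domains $D_k$ exhaust the plane, and their diameters are at most $C^k$, uniformly in $R$. Since $u-r_k\in H_0^1(D_k)$, the maps $Y^R$ are locally bounded in $H^1$. By Lemma~\ref{lem:local}, a subsequence converges in $C^\infty_{\rm loc}(\Omega)$ to a conformal $\frac12$-solution $Y=(X,h)$ on $\Omega$. We may assume that each level $r_k$ converges as well.

From now on $D_k\subset\Omega$ and $r_k$ denote the objects belonging to a value $R=R(k)$. We choose $R(k)$ so large that $\frac32\le r_{k+1}/r_k\le5$ and
\begin{equation}\label{close}
\|Y^{R(k)}-Y\|_{L^\infty(D_k)}+\|\nabla(Y^{R(k)}-Y)\|_{L^2(D_k)}\le1/r_k .
\end{equation}

\textit{Step 3. The initial data.}
Consider the map $Y^{R(k)}/r_k$ on $D_k$, and let $Z:=\{|X^\flat|<\kappa/2\}\subset\R^3$. Let $\mu_k$ be the image of the measure $|W|\,dxdy$ under $(X,N)$, restricted to $Z\times S^2$. Let $\mu$ be any subsequential weak limit of $\mu_k$.

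By \eqref{good}, the winding number of $X^\flat(\partial D_k)$ agrees a.e.\ in $B_{\kappa/2}$ with the characteristic function of $\Omega$ or of $-\Omega$. So
\begin{equation}\label{degree}
\int\psi(X^\flat)N_3\,d\mu_k=\int_{\pm\Omega}\psi\qquad\text{for }\psi\in C_c(B_{\kappa/2}).
\end{equation}
We use \eqref{chain} for the fields $\xi^j$ of Lemma~\ref{lem:fields}, letting first $k\to\infty$ and then $j\to\infty$. By \eqref{axis}, $\mu_k(\{|X_3|\ge1\})\to0$, so \eqref{degree} holds for $\mu$. By \eqref{coer} and \eqref{degree}, the image of $\mu$ under $X^\flat$ is absolutely continuous. Moreover
\[
\int(1-\xi^j\cdot N)\,d\mu\le8\df(\xi^j)\to0 .
\]
By Lemma~\ref{lem:fields} and Fatou's lemma, $\mu$ is concentrated on $\Cn\times S^2$. A subsequence of $\xi^j$ converges to $N_\Cn$ a.e.\ on $\Cn$, so $N=N_\Cn$ holds $\mu$-a.e. Hence the sign in \eqref{degree} is $+$, and this formula identifies $\mu$ as the measure induced by $(X,N_\Cn)$ from $\mathcal H^2$ on $\Cn\cap Z$. In particular the whole sequence converges. By \eqref{close}, the same convergence holds for the maps $X/r_k$ on $D_k$.

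It follows that $X$ is not constant, so $(X,h/2)$ is a profile. Given $M\ge1$, let $k$ be the least index with $t^{1/4}r_k\ge M$, and put $D(t):=D_k$. For small $t$ we have $t^{1/4}r_k\le5M$. Since $\Cn$ is a cone, Definition~\ref{def:ss}(ii) holds for all $\psi$ supported in $\{|X^\flat|<\kappa M/2\}$. Letting $M\to\infty$ sufficiently slowly as $t\to0^+$, we obtain both (i) and (ii).
\end{proof}

\begin{remark}\rm
Theorem~\ref{thm:main} covers, for example, all conical polyhedral graphs, including the corner of a cube. The system \eqref{sys} holds at the branch points too, so they are not sources of mass. We do not claim that the profile is unique, embedded or free of branch points, nor that it stays on one side of the wall. Properness is proved only in the setting of the next subsection.
\end{remark}

\subsection{Behavior at infinity for smooth cones}\label{sub:smooth}

\begin{theorem}\label{thm:smooth}
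In case (W), assume that $a$ is smooth away from the origin, and let $(X,H)$ be the profile constructed above. Then $H$ is bounded and $X^\flat:\R^2\to\R^2$ is proper. There is $\rho_0>0$ such that $X$ maps $\{|X^\flat|>\rho_0\}$ diffeomorphically onto the graph of a function $w$ over $\R^2\setminus\overline{B_{\rho_0}}$, and
\[
|w(p)-a(p)|+|\nabla w(p)-\nabla a(p)|\to0\qquad\text{as }|p|\to\infty .
\]
\end{theorem}

In particular, there are at most finitely many branch points, Definition~\ref{def:ss}(ii) holds with $D(t)$ replaced by $\R^2$, and the Hausdorff distance between $\Gamma(t)$ and $\Cn$ is $O(t^{1/4})$.

\begin{proof}
In this proof constants may depend on $a$. Let $d:=X_3-a(X^\flat)$, and let $N_a(X)$ be the normal of $\Cn$ above $X^\flat$. Take $\xi:=\chi_1N_a^\top$, where $\chi_1$ is a $0$-homogeneous cut-off function supported near $\Cn$, with $\chi_1=1$ on $\Cn$ and $1-\chi_1\ge d^2/(C|X|^2)$. Then $\xi$ is admissible and $\df(\xi)=0$.

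Fix a small $\varepsilon>0$ and then a large $s$. Let $\hat\xi:=\chi(|X|)\xi$, where $\chi=0$ on $[0,s]$, $\chi=1$ near infinity, and $0\le\varrho\chi'(\varrho)\le\varepsilon$. Define $f$ and $F$ by this field, and put $\phi:=\dv\hat\xi=\chi\dv\xi$. By \eqref{deta},
\begin{equation}\label{deta2}
d\eta_{\hat\xi}=f+\tfrac12|\nabla h|^2-|X|\chi'\,\xi\cdot W+\phi\,X\cdot W .
\end{equation}
Where $|X^\flat|$ is large, we have
\begin{equation}\label{tilt}
\bigl(|N-N_a|^2+d^2/|X|^2\bigr)|W|\le Cf .
\end{equation}

\textit{Step 1. Decay of the excess.}
Let $G_r$ be the component of $\{u<r\}$ which contains $0$, and put $U(z):=\inf\{r\mid z\in G_r\}$. The function $U$ is locally Lipschitz, with $U\ge u$ and $|\nabla U|\le|\nabla u|$. We claim that
\begin{equation}\label{decay}
\int_{\R^2}U^{3/2}f<\infty .
\end{equation}

Since $u^2$ is subharmonic, $G_r$ is simply connected. For large $r$ it lies between two of the domains $D_k$, with levels in $[r/6,6r]$. By \eqref{chain}, \eqref{coer} and \eqref{degree}, the integral of $|\nabla X|^2$ over $D_k\cap\{|X|\le2r_k^{1/2}\}$ is $O(r_k^{3/2})$. So the choice of the truncation does not matter in \eqref{chain}, and we obtain
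\[
E(G_r)\le Cr^2,\qquad F(G_r)\le Cr^{3/2},\qquad\int_{G_r}|d\eta_{\hat\xi}|\le Cr^{7/4}.
\]
For the last bound we used $|X\cdot W|\le|X||\nabla X|f^{1/2}$. By \eqref{Kmono}, the map $Y/r$ satisfies $K(G_r)\to2\pi$.

For a large regular value $r$ of $u$, the curve $c_r:=\partial G_r$ is a slice with $u_\nu>0$. Let $\delta$ be given by Lemma~\ref{lem:slice}, and call $r$ \emph{tame} if $F'(c_r)\le\delta r/2$. For large tame $r$, the lemma applies to $Y/r$. It shows that $c_r$ is good and that
\begin{equation}\label{SV2}
\Bigl|\int_{c_r}\eta_{\hat\xi}\Bigr|\le\frac r2F'(c_r)+\varepsilon J(G_r\setminus G_{\kappa r/16})+C_\varepsilon r^{-2}.
\end{equation}
If $r$ is large and not tame, then \eqref{SV2} holds as well, since its left-hand side is $O(r^{7/4})$. Let \eqref{SV2} hold for a.e.\ $r\ge\underline r$, where $\underline r\ge s$.

For $\bar r>\underline r$, put $\psi(r):=\min\{r^{3/2},\bar r^{27/8}r^{-15/8}\}$ for $r\ge\underline r$, and $\psi(r):=\psi(\underline r)$ otherwise. Then $|r\psi'|\le\frac{15}8\psi$, and $T:=\int\psi(U)f$ is finite. Fubini's theorem and \eqref{SV2} give
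\[
\int\psi(U)\,d\eta_{\hat\xi}=-\int_{\underline r}^\infty\psi'(r)\int_{c_r}\eta_{\hat\xi}\,dr\le\Bigl(\frac{15}{16}+C\varepsilon\Bigr)T+C_\varepsilon .
\]
We have $X\cdot W=-2\Delta h$ and $|\nabla(\psi(U)\phi(X))|\le C\psi(U)(s+|X|)^{-2}|\nabla Y|$. Integrating by parts in the last term of \eqref{deta2}, we obtain for large $s$
\[
T\le\Bigl(\frac{15}{16}+C\varepsilon\Bigr)T+C_\varepsilon+\int\psi(U)\,q(|X^\flat|)|\nabla X|^2 .
\]
Here $q$ is a continuous function with $0\le q(\varrho)\le\min\{2\varepsilon,C_\varepsilon(1+\varrho)^{-4}\}$.

For each large $i$ choose a tame level in $[4^i,2\cdot4^i]$, and let $S_i$ be the ring between two consecutive such slices. Both slices are good and have winding number one. Hence
\[
\int_{S_i}q(|X^\flat|)W_3=-\int_{\partial S_i}\Bigl(\int_{|X^\flat|}^\infty q(\varrho)\varrho\,d\varrho\Bigr)d\vartheta=O(4^{-2i}).
\]
By \eqref{coer} and summation over $i$, we get $\int\psi(U)q|\nabla X|^2\le C\varepsilon T+C_\varepsilon$. For small $\varepsilon$ this bounds $T$ independently of $\bar r$, and \eqref{decay} follows.

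\textit{Step 2. Boundedness of $h$.}
Let $r$ be large and $\omega:=r^{-3/2}$. By \eqref{decay} there are tame levels in $[r,2r]$ and $[4r,8r]$ with $F'\le\omega/r$. The ring $S$ between the two slices satisfies $F(S)\le\omega$, and \eqref{poinc} gives $|h|<1$ on $\partial S$.

Put $g:=\min\{(|h|-1)_+,1\}$. Testing the equation for $X_3$ with $g^2/h$ gives $\int_Sg^2W_3\le C\int_Sg|\nabla h||\nabla X|$. By \eqref{coer} it follows that $\int_Sg^2|\nabla X|^2\le C\omega$. By the coarea formula there is a regular value $\theta\in(2,3)$ of $|h|$ such that the $X$-length of $S\cap\{|h|=\theta\}$ is at most $C\omega$.

Every point of $S$ with $|h|>3$ lies in a Jordan domain $O\subset G_{8r}$ bounded by a component of this level set. We have $|\int_OW_3|\le C\omega^2$, so \eqref{coer} gives $\int_O|\nabla X|^2\le CF(O)+C\omega^2$. Since $\int_{G_r}|\nabla X|^2\ge r^2/C$, the domain $O$ cannot contain $G_r$. Thus $O\subset S$ and $\int_O|\nabla X|^2\le C\omega$.

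Let $l$ be the diameter of $X(O)$. By the maximum principle, $\osc_Ou^2\le\Lambda:=9+16rl$. The function $v:=\max_Ou^2-u^2+\Lambda$ takes values in $[\Lambda,2\Lambda]$, and $-\Delta v=2|\nabla Y|^2$. We use the inequality $\int\zeta^2(-\Delta v)/v\le\int|\nabla\zeta|^2$ with $\zeta=h-h|_{\partial O}$. It gives $\int_Oh^2|\nabla X|^2\le C\Lambda\omega$, and so $\int_O|\Delta X|\le C\Lambda^{1/2}\omega$.

We also have the following conformal version of Topping's diameter bound~\cite{To}:
\[
l\le C\int_O|\Delta X|+C\int_{\partial O}|dX| .
\]
To prove it, map $O$ minus an arbitrary point conformally onto the half cylinder $\{\tau<0\}\times S^1$. There $X_\varphi$ has mean zero on each circle, and $\Delta X_\varphi=\partial_\varphi\Delta X$. The $\varphi$-derivative of the Green function and the mean-free part of the Poisson kernel are uniformly integrable over the half cylinder. Hence $\iint|X_\tau|=\iint|X_\varphi|$ is bounded by the right-hand side. This controls the distance between the image of the chosen point and the mean of the boundary values, and the bound follows.

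Thus $rl\le Cr^{-1/2}(1+rl)^{1/2}$, and so $rl\le1$ for large $r$. The maximum principle for $u^2$ now gives $h^2\le\Lambda\le25$ in $O$. Therefore $h$ is bounded on $\R^2$.

\textit{Step 3. The end is a graph.}
The degree of $X^\flat|_S$ vanishes on $B_{\kappa r/2}$. By \eqref{coer}, the area of $X|_S$ over $B_{\kappa r/4}$ is therefore at most $C\omega$. On the other hand $H$ is bounded, so the monotonicity formula \cite[\S17]{Si} bounds from below the area of $X|_S$ in every unit ball which is centered on $X(S)$ and misses $X(\partial S)$. Hence $|X^\flat|\ge\kappa r/8$ on $S$. It follows that $U/C\le|X^\flat|\le U$ for large $U$. So $X^\flat$ is proper, and its degree is one.

Let $P_k\in X(\R^2)$ with $|P_k|\to\infty$ and $N_a(P_k)\to N_\infty$. By \eqref{coer} and the degree formula, the surfaces $X-P_k$ have locally bounded area. By \eqref{tilt} and \eqref{decay}, $\int|N-N_\infty|^2|W|\to0$ locally. By Allard's compactness theorem \cite[\S42]{Si}, a subsequence converges to an integral varifold whose support contains $0$. Since $HN\cdot e\to0$ in $L^1_{\rm loc}$ for every $e\perp N_\infty$, the first variation formula shows that the limit is invariant under translations orthogonal to $N_\infty$. So it is a sum of parallel planes. As the degree is one, it is a single plane with multiplicity one.

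By Allard's regularity theorem \cite[\S24]{Si}, the surface near $P_k$ is a $C^{1,1/2}$ graph with multiplicity one and uniform bounds. Consequently $X$ has no branch points outside a compact set, and $N-N_a\to0$ at infinity. There $X^\flat$ has positive Jacobian, so every far point of $\R^2$ has exactly one preimage. This gives the function $w$, and $\nabla(w-a)\to0$.

Finally, let $r=|p|$. By \eqref{tilt} and \eqref{decay},
\[
\int_{B_{r/2}(p)}\bigl(|\nabla(w-a)|^2+r^{-2}(w-a)^2\bigr)\le Cr^{-3/2}.
\]
Comparing the means of $w-a$ over dyadic discs about $p$, down to the radius $1/r$, we obtain $|w(p)-a(p)|\le Cr^{-3/4}\log r$.
\end{proof}

\appendix
%===============
\section{The local estimates}
%===============
We prove Lemma~\ref{lem:local}. Constants may depend on $\Lambda$. By scaling, it suffices to consider a unit disc which either misses $I$ or is centered on $I$, and to obtain estimates in the concentric disc of radius $\frac12$. In the second case we use the reflected map.

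\textit{Step 1. Small energy in small discs.}
Stokes' theorem for $\zeta^2\eta_*$ and \eqref{etastar} give
\begin{equation}\label{cacc}
\int\zeta^2|\nabla Y|^2\le C\int u^2|\nabla\zeta|^2
\end{equation}
for compactly supported Lipschitz functions $\zeta$, which need not vanish on $I$. The $H^1$ bound implies
\begin{equation}\label{logmean}
\frac1\rho\int_{\partial B_\rho(z)}u^2\le C\log\frac1\rho\qquad(|z|\le\tfrac34,\ \rho\le\tfrac18).
\end{equation}
Taking $\zeta$ affine in $\log\log(1/|\cdot-z|)$ on an annulus, we obtain $E(B_\rho(z))\le C/\log\log(1/\rho)$ for small $\rho$.

\textit{Step 2. Boundedness of $u$.}
We claim that $(\frac34-|z|)u(z)\le C$ on $B_{3/4}$. If the disc misses $I$, this follows from the subharmonicity of $u^2$. Otherwise, suppose that the maxima of this function tend to infinity along a sequence of solutions. Let $z_1$ be a maximum point and $M:=u(z_1)$. Then $M\to\infty$, and eventually $u\le2M$ in $B_{10/M}(z_1)$.

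We dilate the variable $z$ by the factor $M$. If $u\le M/2$ on $I\cap B_1(z_1)$, then $(u^2-M^2/2)_+$ is subharmonic in $B_1(z_1)$, which contradicts \eqref{logmean}. So, after a translation along $I$, we have
\begin{equation}\label{blow}
u(0)\ge\frac M2,\qquad u\le2M\ \text{ in }B_4,\qquad E(B_4)\to0,\qquad\int_{\partial B_1\cup\partial B_4}u^2\le C\log M .
\end{equation}
Let $\bar h$ be the mean of $h$ on $\partial B_4$. We apply \eqref{cacc} to the product of $h-\bar h$ and a fixed cut-off function. This gives $\int_{B_3}(h-\bar h)^2|\nabla Y|^2=o(M^2)$, and therefore
\[
\int_{B_3\cap\Omega}|\Delta X|\le C\int_{B_3}|h||\nabla X|^2=o(M).
\]

We pass to the strip $\{|\varphi|<\pi/2\}$ by $z=e^{\tau+i\varphi}$. By \eqref{bc}, the functions
\[
X_1\qquad\text{and}\qquad v:=(\partial_\varphi-ib\,\partial_\tau)(X_2+iX_3)
\]
vanish on both sides of the strip. They decay exponentially as $\tau\to-\infty$. The Dirichlet Green function of the strip and its first derivatives are integrable in each variable, uniformly in the other one. After cutting off at $\tau=\log2$, the Green representation gives
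\[
\iint_{\tau<0}(|\nabla X_1|+|v|)\,d\tau d\varphi\le C\int_{B_3\cap\Omega}|\Delta X|+CE(B_4)^{1/2}=o(M).
\]
The holomorphic function $\Phi$ tends to zero uniformly on $B_1$, and
\[
|X_\tau|\le|X_\varphi|+2|z||\Phi|^{1/2},\qquad|X_\varphi|\le|b||X_\tau|+|v|+|\nabla X_1| .
\]
Since $|b|<1$, we conclude that $\iint_{\tau<0}|X_\varphi|=o(M)$. Finally, Stokes' theorem for $\tau\eta_*$ yields
\[
0\le\iint_{\tau<0}(-\tau)\,d\eta_*=\iint_{\tau<0}\Bigl(\tfrac12\partial_\tau u^2-b\,(e_1\times X)\cdot X_\varphi\Bigr)d\tau d\varphi\le-\frac\pi2u(0)^2+o(M^2).
\]
This contradicts \eqref{blow}.

\textit{Step 3. Derivatives.}
By Steps 1 and 2, the first term on the right-hand side of \eqref{meyers} can be absorbed on discs of a fixed small radius. So $Y$ is locally bounded in $W^{1,p}$ with $p>2$. The $L^p$ and Schauder estimates for the Laplacian with the boundary conditions \eqref{bc} (see \cite[Chapter 6]{Mo}) then bound all derivatives. \qed

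\end{document}
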